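# Simon's gap conjecture in all dimensions, and spectral gaps of pinched manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_k=k(k+n-1)$. We prove that a closed minimal submanifold $M^n$ of a unit sphere with $n/\mu_{k+1}\le\sec\le n/\mu_k$ has constant curvature. This holds for every $n\ge3$, every $k\ge1$ and every codimension. The case $n=2$ is U. Simon's conjecture, recently proved by Ding, Ge and Li. Our result comes from an intrinsic theorem: on any closed manifold with $0<K_{\min}\le\sec\le K_{\max}$, the Laplace spectrum lies in $\bigcup_k[K_{\min}\mu_k,K_{\max}\mu_k]$.

## 1. Introduction

All manifolds are smooth and connected. The distinct eigenvalues of $-\Delta$ on the unit sphere $\mathbb S^n$ are $\mu_k=k(k+n-1)$. The spherical harmonics of degree $k$ define a minimal isometric immersion of the $n$-sphere of curvature $n/\mu_k$ into a unit sphere. In 1980, U. Simon conjectured for $n=2$ that a closed minimal surface in a unit sphere whose curvature lies between two consecutive values $n/\mu_k$ has constant curvature.

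### Previous results

For $n=2$, the gaps $k=1,2$ were settled in [BKSS, KS], and Ding, Ge and Li [DGL1] obtained partial results on the third gap. Lin, Wang and Xu [LWX] then used a ladder of holomorphic line bundles to compare all eigenvalues of a two-sphere of curvature at least $1$ with those of $\mathbb S^2$. Ding, Ge and Li [DGL2] proved the reverse comparison and deduced the conjecture for surfaces.

For $n\ge3$, the first gap is due to Itoh [I]. The higher gaps were proved for rotationally symmetric metrics in [DGL2, Theorem 1.5], where the lower bound is needed only on the Ricci curvature. To my knowledge, no gap with $k\ge2$ was known in any dimension $n\ge3$ without additional hypotheses.

### New results

**Theorem A.** *Let $n\ge3$ and $k\ge1$. Let $M^n$ be a closed minimally immersed submanifold of a unit sphere $\mathbb S^N$ such that*
$$\frac{n}{(k+1)(k+n)}\le\sec\le\frac{n}{k(k+n-1)}.$$
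*Then the sectional curvature is constant and equals one of the two bounds.*

The universal cover is therefore a round sphere, immersed by spherical harmonics of degree $k$ or $k+1$. Such immersions were described by do Carmo and Wallach [dCW]. They are not unique in degree at least $4$, so constant curvature is the appropriate conclusion.

In fact a single eigenfunction suffices.

**Theorem B.** *Let $M^n$ be a closed Riemannian manifold, $n\ge3$, and let $\lambda>0$ be an eigenvalue of $-\Delta$. If*
$$\lambda/\mu_{k+1}\le\sec\le\lambda/\mu_k$$
*for some $k\ge1$, then the sectional curvature is constant and equals one of the two bounds.*

**Corollary C.** *If $M^n$ is closed, $n\ge3$, and $0<K_{\min}\le\sec\le K_{\max}$, then*
$$\operatorname{Spec}(-\Delta)\subset\bigcup_{k\ge0}\,[K_{\min}\,\mu_k,\;K_{\max}\,\mu_k].$$
*If the curvature is not constant, no eigenvalue satisfies $K_{\max}\mu_k\le\lambda\le K_{\min}\mu_{k+1}$ for any $k\ge1$.*

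**Corollary D.** *Let $M^n$, $n\ge3$, be a closed immersed submanifold of Euclidean space with parallel mean curvature vector $H=\frac1n\operatorname{tr}\mathrm{II}$. If $n|H|^2/\mu_{k+1}\le\sec\le n|H|^2/\mu_k$ for some $k\ge1$, then $M$ has constant curvature and is minimal in a hypersphere.*

Round spheres show that the endpoints in Corollary C are sharp. The corollary locates the spectrum but does not count the eigenvalues in each band. Sectional curvature cannot be replaced by $\operatorname{Ric}/(n-1)$ in Theorem A: the Einstein Clifford hypersurfaces $S^m\times S^m$, $m\ge2$, would violate the case $k=1$.

### Method

The idea of climbing a ladder of first-order operators comes from [LWX]. We use the Guillemin–Kazhdan operators [GK] on trace-free symmetric tensors, in the sphere-bundle formalism of [PSU, GPSU].

Two features of the two-dimensional argument are lost when $n\ge3$. The kernels of the ladder operators no longer have topologically determined dimensions. Also, the Weitzenböck formula contains an extra curl term of unfavourable sign.

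We replace the counting of kernels by a chain of resolvents (Section 3). At each rung the chain splits a tensor into two parts, one tested against the lower curvature bound and one against the upper bound. We then control the accumulated curl by a commutation identity that involves the Jacobi operator but no derivative of the curvature (Sections 4 and 5).

## 2. Identities on the unit sphere bundle

Throughout, $M^n$ is closed and $n\ge3$. Put
$$\Lambda_j=j(j+n-2),\qquad c_j=2j+n-2,$$
so that $\mu_j-\mu_{j-1}=c_j$.

Give the unit sphere bundle $SM$ the Liouville measure, with fibres of mass one. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for real $L^2$ products and norms. Let $X$ be the geodesic vector field. The vertical and horizontal gradients $\nabla_Vf$ and $\nabla_Hf$ are sections of the bundle with fibre $v^\perp$ over $(x,v)$. On this bundle $X$ acts by covariant differentiation, and $R$ denotes the Jacobi operator $w\mapsto\operatorname{Rm}(w,v)v$.

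We use the following standard facts [PSU, §§1–3], which do not require orientability.

* $X$ is skew-adjoint on functions and on sections, and
$$X\nabla_V-\nabla_VX=-\nabla_H,\qquad X\nabla_H-\nabla_HX=R\nabla_V.\tag{2.1}$$
* Let $\Omega_j$ be the space of smooth functions on $SM$ that are spherical harmonics of degree $j$ on each fibre. These correspond to trace-free symmetric $j$-tensors. On $\Omega_j$ we have $\nabla_V^*\nabla_V=\Lambda_j$.
* $X=X_++X_-$, where $X_\pm:\Omega_j\to\Omega_{j\pm1}$ and $X_+^*=-X_-$. As an operator on tensor fields over $M$, $X_+$ has injective symbol.

For $f\in\Omega_j$ with $j\ge1$, write $f_\pm=X_\pm f$. As in [GPSU], define $Zf$ by
$$\nabla_Hf=\nabla_V\Big(\frac{f_+}{j+1}-\frac{f_-}{j+n-3}\Big)+Zf.\tag{2.2}$$
For $f\in\Omega_0$ we have $\nabla_Hf=\nabla_VXf$, and we set $Zf=0$.

**Lemma 2.1.** *The spaces $Z\Omega_j$ are mutually orthogonal, and they are orthogonal to all vertical gradients.*

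*Proof.* Fix $x\in M$ and regard elements of $\Omega_i$ as homogeneous harmonic polynomials in $v\in T_xM$. Let $\partial$ be the gradient in $v$. Let $Df=\sum_i(\nabla_{e_i}f)e_i$, where $\nabla$ is the covariant derivative of the corresponding tensor.

Then $\langle v,Df\rangle=f_++|v|^2f_-$. Taking the Laplacian in $v$ gives $\operatorname{div}_vDf=c_jf_-$. On the unit sphere $\nabla_Hf=Df-(Xf)v$, so $Zf$ is the restriction of
$$Df-\frac{\partial f_+}{j+1}+\frac{|v|^2\partial f_--c_{j-1}f_-\,v}{j+n-3}.$$
Both $|v|^2\partial f_-$ and $c_{j-1}f_-v$ have Laplacian $2c_{j-1}\partial f_-$. Hence the components of this field are harmonic of degree $j$, which proves the first assertion.

The divergence of the field is
$$\Big(c_j+\frac{2(j-1)-c_{j-1}(j+n-1)}{j+n-3}\Big)f_-=0.$$
It is homogeneous and tangent to the unit sphere, so it is also divergence-free on that sphere. This proves the second assertion. ∎

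On $\Omega_j$ define the normalized operators
$$B_j=\sqrt{\frac{c_jc_{j+1}}{(j+1)(j+n-2)}}\;X_+,\qquad C=\sqrt{(j+1)(j+n-3)}\;Z.$$
Then $B_0=\sqrt n\,X$ and $B_0^*B_0=-\Delta$. For $j\ge1$ put
$$\ell_j=\frac{c_j}{\Lambda_j(j+1)(j+n-3)},\qquad e_j^+=\sqrt{c_jc_{j+1}\frac{j+1}{j+2}},\qquad e_j^-=\sqrt{c_jc_{j+1}\frac{j+n-2}{j+n-3}}.$$

**Lemma 2.2.** *We have $CB_0=0$. For $j\ge1$, $f\in\Omega_j$ and $g\in\Omega_{j+1}$,*
$$\|B_{j-1}^*f\|^2=\|B_jf\|^2+\frac{c_j}{\Lambda_j}(R\nabla_Vf,\nabla_Vf)-\ell_j\|Cf\|^2,\tag{2.3}$$
$$(CB_jf,Cg)=(Cf,CB_j^*g)-e_j^+(R\nabla_Vf,Cg)-e_j^-(R\nabla_Vg,Cf).\tag{2.4}$$

Formula (2.3) is the known Pestov identity on $\Omega_j$. We include its proof to fix the constants.

*Proof.* By (2.1) and (2.2),
$$X\nabla_Vf=\nabla_V\Big(\frac{j}{j+1}f_++\frac{j+n-2}{j+n-3}f_-\Big)-Zf.$$
Using Lemma 2.1, we obtain
$$(\nabla_Hf,X\nabla_Vf)=\frac{j(j+n-1)}{j+1}\|f_+\|^2-\frac{(j-1)(j+n-2)}{j+n-3}\|f_-\|^2-\|Zf\|^2,$$
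$$(\nabla_HXf,\nabla_Vf)=j\|f_+\|^2-(j+n-2)\|f_-\|^2.$$
By the second formula in (2.1), these two quantities sum to $-(R\nabla_Vf,\nabla_Vf)$. Multiplying by $c_j/\Lambda_j$ gives (2.3).

Write $\equiv$ for equality modulo vertical gradients. For every $h\in\Omega_i$ we have $\nabla_Hh\equiv Zh$ and $X\nabla_Vh\equiv-Zh$.

If $u\in\Omega_0$, then (2.1) gives $X\nabla_VXu=X\nabla_Hu=\nabla_HXu$. Hence $2ZXu\equiv0$, and $CB_0=0$ by Lemma 2.1.

Next apply $X$ to (2.2) and use (2.1):
$$XZf\equiv\frac{j+2}{j+1}Zf_++\frac{j+n-4}{j+n-3}Zf_-+R\nabla_Vf.$$
Insert this formula and its analogue for $g$ into $(XZf,Zg)+(Zf,XZg)=0$. By Lemma 2.1,
$$\frac{j+2}{j+1}(Zf_+,Zg)+\frac{j+n-3}{j+n-2}(Zf,Zg_-)+(R\nabla_Vf,Zg)+(R\nabla_Vg,Zf)=0.$$
Multiplying by $\sqrt{c_jc_{j+1}(j+1)(j+n-2)}$ gives (2.4). ∎

## 3. A chain of resolvents

Sections 3–5 prove the following statement, from which all our results follow.

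**Proposition 3.1.** *Let $-\Delta u=\lambda u$ with $\lambda>0$, and let $k\ge1$. Suppose that*
$$a:=\lambda/\mu_{k+1}\le\sec\le\lambda/\mu_k=:b.$$
*At each point where $\nabla u\ne0$, either all planes containing $\nabla u$ have curvature $a$, or all have curvature $b$.*

Put
$$\varepsilon=b-a,\qquad\alpha_j=\lambda-b\mu_j,\qquad\beta_j=\lambda-a\mu_j.$$
Thus $\beta_j-\alpha_j=\varepsilon\mu_j$ and $\alpha_k=\beta_{k+1}=0$. We also have
$$\beta_j\le\alpha_{j-1}\quad(2\le j\le k),\qquad 1<\sqrt{\beta_j/\alpha_j}<\tfrac53\quad(1\le j<k).\tag{3.1}$$
The first inequality holds because $\mu_j/\mu_{j-1}$ decreases in $j$ and $b/a=\mu_{k+1}/\mu_k$. For the second, note that $k\ge2$ and
$$\frac{\beta_j}{\alpha_j}=\frac ab\cdot\frac{\mu_{k+1}-\mu_j}{\mu_k-\mu_j}\le1+\frac{c_{k+1}}{c_k}\le\frac{12}5<\frac{25}9.$$

Define positive constants
$$(s_j,\sigma_j,y_j)=\begin{cases}\big(\sqrt{\alpha_j\beta_j},\ \sqrt{\alpha_j}+\sqrt{\beta_j},\ \alpha_j^{-1/2}\big),&1\le j<k,\\[3pt]\big(\tfrac32\beta_k,\ \tfrac52\sqrt{\beta_k},\ \tfrac53\beta_k^{-1/2}\big),&j=k.\end{cases}$$

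Start with $u_1=B_0u$. For $j=1,\dots,k$ define $f_j\in\Omega_j$ and $u_{j+1}\in\Omega_{j+1}$ by
$$(B_j^*B_j+s_j)f_j=\sigma_ju_j,\qquad u_{j+1}=B_jf_j.\tag{3.2}$$
The operator $B_j^*B_j+s_j$ is elliptic, self-adjoint and positive, so there is a unique smooth solution.

Define $p_j,q_j\in\Omega_j$ by the invertible linear system
$$u_j=p_j+q_j,\qquad f_j=\beta_j^{-1/2}p_j+y_jq_j,\tag{3.3}$$
and set $p_{k+1}=u_{k+1}$ and $q_{k+1}=0$. For all $1\le j\le k$, these definitions give
$$B_j^*u_{j+1}=\sigma_ju_j-s_jf_j=\sqrt{\beta_j}\,p_j+\sqrt{\alpha_j}\,q_j.\tag{3.4}$$

Finally, put $U_j=Cu_j$ and
$$G_j=((R-a)\nabla_Vp_j,\nabla_Vp_j)+((b-R)\nabla_Vq_j,\nabla_Vq_j).$$
The pinching hypothesis gives $G_j\ge0$, and Lemma 2.2 gives $U_1=0$.

**Lemma 3.2.** *We have*
$$\mathcal G:=\sum_{j=1}^{k+1}\frac{c_j}{\Lambda_j}G_j\ \le\ \mathcal L:=\sum_{j=1}^{k+1}\ell_j\big(U_j,C(p_j-q_j)\big).$$

*Proof.* For $1\le j\le k+1$ set
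$$\Phi_j=\|B_{j-1}^*p_j\|^2-\|B_{j-1}^*q_j\|^2-\beta_{j-1}\|p_j\|^2+\alpha_{j-1}\|q_j\|^2,$$
$$\Psi_j=\|B_jp_j\|^2-\|B_jq_j\|^2-\beta_j\|p_j\|^2+\alpha_j\|q_j\|^2.$$
Since $\beta_{j-1}-\beta_j=ac_j$ and $\alpha_{j-1}-\alpha_j=bc_j$, identity (2.3) gives
$$\sum_{j=1}^{k+1}(\Phi_j-\Psi_j)=\mathcal G-\mathcal L.$$
Moreover,
$$\Phi_1=((B_0B_0^*-\lambda)u_1,p_1-q_1)=0,\qquad\Psi_{k+1}=\|B_{k+1}u_{k+1}\|^2\ge0.$$
It therefore suffices to prove $\Psi_j\ge\Phi_{j+1}$ for $1\le j\le k$. We drop the index $j$ from $B,p,q,\alpha,\beta$.

Suppose $j<k$. Put $\tilde p=Bp/\sqrt\beta$ and $\tilde q=Bq/\sqrt\alpha$. By (3.2)–(3.4),
$$u_{j+1}=\tilde p+\tilde q,\qquad BB^*u_{j+1}=\beta\tilde p+\alpha\tilde q,$$
and
$$\beta\|p\|^2-\alpha\|q\|^2=(B^*u_{j+1},\sqrt\beta\,p-\sqrt\alpha\,q)=(\tilde p+\tilde q,\beta\tilde p-\alpha\tilde q).$$
Hence $\Psi_j=-(\beta-\alpha)(\tilde p,\tilde q)$. Write $p_{j+1}=\tilde p+w$, so that $q_{j+1}=\tilde q-w$. Then
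$$\begin{aligned}\Phi_{j+1}&=(\beta\tilde p+\alpha\tilde q,\ \tilde p-\tilde q+2w)-\beta\|\tilde p+w\|^2+\alpha\|\tilde q-w\|^2\\&=\Psi_j-(\beta-\alpha)\|w\|^2\le\Psi_j.\end{aligned}$$

For $j=k$ we have $\alpha=0$, $B^*u_{k+1}=\sqrt\beta\,p$ and $\sqrt\beta\,u_{k+1}=Bp+\frac53Bq$. Therefore
$$\Psi_k-\Phi_{k+1}=\|Bp-\sqrt\beta\,u_{k+1}\|^2-\|Bq\|^2=\tfrac{16}9\|Bq\|^2\ge0.\qquad∎$$

We will show that all the curls $U_j$ vanish. Lemma 3.2 then forces every $G_j$ to vanish.

## 4. Two estimates

The first estimate bounds the curvature terms in (2.4) by the quantities $G_j$.

**Lemma 4.1.** *Let $p,q\in\Omega_j$ and put*
$$G=((R-a)\nabla_Vp,\nabla_Vp)+((b-R)\nabla_Vq,\nabla_Vq).$$
*Let $Y^+,Y^-$ be sections that are $L^2$-orthogonal to each other and to all vertical gradients. If $0<y_0<y\le\frac53y_0$, then*
$$S=(R\nabla_V(y_0p+yq),Y^+)+(R\nabla_V(p+q),Y^-)$$
*satisfies*
$$S^2\le\varepsilon\,G\,\big(y^2\|Y^+\|^2+\tfrac54\|Y^-\|^2\big).$$

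*Proof.* Put $Y=\frac{y+y_0}2Y^++Y^-$ and $Y'=\frac{y-y_0}2Y^+$. Orthogonality to vertical gradients gives
$$S=((R-a)\nabla_Vp,\,Y-Y')-((b-R)\nabla_Vq,\,Y+Y').$$
The operators $R-a$ and $b-R$ are nonnegative. By Cauchy–Schwarz, $S^2\le GW$, where
$$\begin{aligned}W&=((R-a)(Y-Y'),Y-Y')+((b-R)(Y+Y'),Y+Y')\\&=\varepsilon\big(\|Y\|^2+\|Y'\|^2\big)+2((a+b-2R)Y,Y')\le\varepsilon\big(\|Y\|+\|Y'\|\big)^2.\end{aligned}$$
Let $\rho=(y-y_0)/(y+y_0)$, so that $0<\rho\le\frac14$. Then
$$\big(\|Y\|+\|Y'\|\big)^2\le(1+\rho)\big(\|Y\|^2+\rho^{-1}\|Y'\|^2\big)=y^2\|Y^+\|^2+(1+\rho)\|Y^-\|^2.\qquad∎$$

The second estimate concerns only the constants. For $j\ge1$ put $\omega_j=\ell_j/\mu_j$ and
$$\xi_j=\frac{\omega_j\Lambda_j(e_j^+)^2}{c_j}=\frac{c_jc_{j+1}}{j(j+2)(j+n-3)(j+n-1)},$$
$$\eta_j=\frac{5\,\omega_j\Lambda_{j+1}(e_j^-)^2}{4c_{j+1}}=\frac{5c_j^2}{4j^2(j+n-3)^2}.$$
Define
$$z_1=\frac1{\eta_1},\qquad z_j=\frac{j+2}8\quad(j\ge2).$$

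**Lemma 4.2.** *For every $n\ge3$ the following hold.*

1. *$\xi_jz_j<\frac38$ for $j\ge1$, and $\eta_jz_j<1$ for $j\ge2$.*
2. *$\xi_j+\ell_{j+1}/\ell_j<\frac65$ for $j\ge2$.*
3. *For $j\ge2$,*
$$\frac{\omega_{j-1}}{\omega_j}\,z_{j-1}(1-\xi_{j-1}z_{j-1})>T_j:=1+\frac{(z_j-\frac12)^2}{z_j(1-\eta_jz_j)}.$$

*Proof.* The ratios $c_j/(j+n-3)$ and $c_{j+1}/(j+n-1)$ decrease in $n$. Hence
$$\xi_j\le\frac{(2j+1)(2j+3)}{j^2(j+2)^2}<\frac{2(2j+1)}{j^2(j+2)},\qquad\eta_j\le\frac{5(2j+1)^2}{4j^4}.\tag{4.1}$$
Since $c_j\ge j+n-3$ and $\mu_j/\mu_{j-1}\ge j/(j-1)$, we also have
$$\frac{\ell_{j+1}}{\ell_j}=\frac j{j+2}\cdot\frac{c_{j+1}(j+n-3)}{c_j(j+n-1)}\le\frac j{j+2},\qquad\frac{\omega_{j-1}}{\omega_j}\ge\frac{j(j+1)}{(j-1)^2}.\tag{4.2}$$

*(1)* We have $\xi_1z_1=\frac{4(n^2-4)}{15n^2}<\frac4{15}$. For $j\ge2$, (4.1) gives $\xi_jz_j<\frac{2j+1}{4j^2}\le\frac5{16}$. It also gives $\eta_2z_2\le\frac{125}{128}$ and
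$$\eta_jz_j\le\frac1{j-1}\qquad(j\ge3),\tag{4.3}$$
because for $j\ge3$
$$32j^4-5(j-1)(j+2)(2j+1)^2=j^2(12j^2-40j+15)+35j+10>0.$$

*(2)* For $j=2$ the sum is at most $\frac{35}{64}+\frac12<\frac65$. For $j\ge3$, (4.1) gives $\xi_j<2/(j+2)$, so the sum is less than $1$.

*(3)* For $j=2$ we have $T_2=1$, and the left side equals
$$\frac{24(n+1)(n-2)}{5n(n+2)}\Big(1-\frac{4(n^2-4)}{15n^2}\Big).$$
This is $\frac{736}{675}$ for $n=3$, and it is at least $2\cdot\frac{11}{15}$ for $n\ge4$.

For $j\ge3$ put $i=j-1$. By (4.1) and (4.2), eight times the left side is at least
$$\frac{(i+1)(i+2)(8i^3+12i^2-8i-3)}{8i^4}.$$
By (4.3), $8T_j\le(i^2+7i+24)/(i+3)$. The difference of these two bounds, multiplied by $8i^4(i+3)$, is
$$4i^3(i-5)^2+(29i^3-34i^2-81i-18).$$
This equals $204$ for $i=2$. For $i\ge3$ the second summand is positive, since $29i^3\ge34i^2+159i$. ∎

## 5. Vanishing of the curls

We return to the chain of Section 3.

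**Lemma 5.1.** *$U_j=0$ for $1\le j\le k+1$.*

*Proof.* **Step 1: a weighted inequality.** Put $F_j=Cf_j$. Apply (2.4) with $f=f_j$ and $g=u_{j+1}$, and use (3.4). For $1\le j\le k$ this gives
$$\|U_{j+1}\|^2-\sigma_j(U_j,F_j)+s_j\|F_j\|^2=-e_j^+(R\nabla_Vf_j,U_{j+1})-e_j^-(R\nabla_Vu_{j+1},F_j).\tag{5.1}$$

Let $t_1,\dots,t_k$ be positive numbers, to be chosen below, and put $\theta_j=4s_j\omega_jt_j/\varepsilon$. Multiply (5.1) by $\theta_j$ and sum over $j$. The right side becomes $-\sum_{j=1}^{k+1}S_j$, where
$$S_j=\theta_je_j^+(R\nabla_Vf_j,U_{j+1})+\theta_{j-1}e_{j-1}^-(R\nabla_Vu_j,F_{j-1}).$$
Here and in the next formula, terms containing $\theta_0$ or $\theta_{k+1}$ are omitted.

Lemma 4.1 applies to $S_j$ with
$$Y^+=\theta_je_j^+U_{j+1},\qquad Y^-=\theta_{j-1}e_{j-1}^-F_{j-1},\qquad y_0=\beta_j^{-1/2},\qquad y=y_j.$$
Its hypotheses follow from Lemma 2.1, (3.1) and (3.3). For $j=k+1$ we have $Y^+=0$, and any admissible $y_0,y$ will do. By the arithmetic–geometric mean inequality,
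$$|S_j|\le\frac{c_j}{\Lambda_j}G_j+\frac{\varepsilon\xi_jy_j^2\theta_j^2}{4\omega_j}\|U_{j+1}\|^2+\frac{\varepsilon\eta_{j-1}\theta_{j-1}^2}{4\omega_{j-1}}\|F_{j-1}\|^2.$$

The first terms on the right sum to $\mathcal G$, and $\mathcal G\le\mathcal L$ by Lemma 3.2. Set
$$V_j=s_jF_j,\qquad r_j=s_jy_j^2,\qquad h_j=s_jt_j(1-r_j\xi_jt_j).$$
Moving the other terms to the left and multiplying by $\varepsilon/4$, we obtain
$$\sum_{j=1}^k\omega_j\Big[h_j\|U_{j+1}\|^2-t_j\sigma_j(U_j,V_j)+t_j(1-\eta_jt_j)\|V_j\|^2\Big]\le\frac\varepsilon4\mathcal L.\tag{5.2}$$

**Step 2: regrouping.** Solving (3.3) gives
$$p_j-q_j=\frac{\sigma_j(\sigma_ju_j-2s_jf_j)}{\beta_j-\alpha_j}\quad(j<k),\qquad p_k-q_k=4u_k-3\sqrt{\beta_k}\,f_k.$$
We have $\varepsilon\ell_j=(\beta_j-\alpha_j)\omega_j$ and $\varepsilon=\beta_k/\mu_k$. Hence the $j$-th term of $\varepsilon\mathcal L/4$ equals
$$\begin{cases}\omega_j\big[\tfrac14\sigma_j^2\|U_j\|^2-\tfrac12\sigma_j(U_j,V_j)\big],&j<k,\\[3pt]\omega_k\big[\beta_k\|U_k\|^2-\tfrac15\sigma_k(U_k,V_k)\big],&j=k,\\[3pt]\tfrac14\omega_k\beta_k(\ell_{k+1}/\ell_k)\|U_{k+1}\|^2,&j=k+1.\end{cases}$$

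Recall that $U_1=0$, and note that $r_k=25/6$. Thus (5.2) reads
$$\sum_{j=1}^{k+1}E_j\le0.\tag{5.3}$$
The first and last terms are
$$E_1=\omega_1t_1(1-\eta_1t_1)\|V_1\|^2,$$
$$E_{k+1}=\frac{\omega_k\beta_k}4\Big[6t_k\Big(1-\frac{25}6\xi_kt_k\Big)-\frac{\ell_{k+1}}{\ell_k}\Big]\|U_{k+1}\|^2.$$
For $2\le j<k$,
$$E_j=\big(\omega_{j-1}h_{j-1}-\tfrac14\omega_j\sigma_j^2\big)\|U_j\|^2-\omega_j\big(t_j-\tfrac12\big)\sigma_j(U_j,V_j)+\omega_jt_j(1-\eta_jt_j)\|V_j\|^2.$$
If $k\ge2$, the remaining term is
$$E_k=\big(\omega_{k-1}h_{k-1}-\omega_k\beta_k\big)\|U_k\|^2-\omega_k\big(t_k-\tfrac15\big)\sigma_k(U_k,V_k)+\omega_kt_k(1-\eta_kt_k)\|V_k\|^2.$$

We now choose the $t_j$ so that $E_1\ge0$ and $E_j\ge\delta_j\|U_j\|^2$, with $\delta_j>0$, for $2\le j\le k+1$. By (5.3), this proves the lemma.

**Step 3: the case $k\ge2$.** Take $t_j=z_j$ for $j<k$, and $t_k=\frac15$. Then $E_1=0$. The bracket in $E_{k+1}$ equals $\frac65-\xi_k-\ell_{k+1}/\ell_k$, which is positive by Lemma 4.2(2).

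For $j<k$ we have $r_j=\sqrt{\beta_j/\alpha_j}\in(1,\frac53)$ and $s_j=\alpha_jr_j$. If $1\le r\le\frac53$ and $0\le\zeta\le\frac38$, then
$$r(1-r\zeta)-(1-\zeta)=(r-1)\big(1-(r+1)\zeta\big)\ge0.$$
Lemma 4.2(1) therefore gives $h_j\ge\alpha_jz_j(1-\xi_jz_j)$. Combining this with Lemma 4.2(3) and (3.1),
$$\omega_{j-1}h_{j-1}>\omega_j\alpha_{j-1}T_j\ge\omega_j\beta_jT_j\qquad(2\le j\le k).\tag{5.4}$$

For $2\le j<k$, completing the square in $V_j$ gives
$$E_j\ge\big(\omega_{j-1}h_{j-1}-\tfrac14\omega_j\sigma_j^2T_j\big)\|U_j\|^2.$$
The coefficient is positive by (5.4), because $\sigma_j^2\le4\beta_j$.

In $E_k$ the cross term vanishes. The coefficient of $\|V_k\|^2$ is positive, because $\eta_k<1/z_k\le2$. The coefficient of $\|U_k\|^2$ is positive by (5.4), because $T_k\ge1$.

**Step 4: the case $k=1$.** Only $E_1$ and $E_{k+1}$ occur. Take
$$t_1=\frac3{25\xi_1}=\frac{9(n-2)}{25(n+2)}.$$
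Then $\eta_1t_1=\frac{9n^2}{20(n^2-4)}<1$, so $E_1\ge0$. The bracket in $E_{k+1}$ equals
$$\frac{27(n-2)}{25(n+2)}-\frac{n^2-4}{3n^2},$$
which is positive because $9n>5(n+2)$. ∎

*Proof of Proposition 3.1.* Lemma 5.1 gives $\mathcal L=0$, so $G_1=0$ by Lemma 3.2.

Write $p_1=\langle P,v\rangle$ and $q_1=\langle Q,v\rangle$, where $P,Q$ are vector fields on $M$ with $P+Q=\sqrt n\,\nabla u$. The vertical gradients of $p_1$ and $q_1$ are the projections of $P$ and $Q$ onto $v^\perp$.

Both integrands in $G_1$ are continuous and nonnegative, so they vanish identically. Thus where $P\ne0$, every plane containing $P$ has curvature $a$. Where $Q\ne0$, every plane containing $Q$ has curvature $b$. Any two vectors lie in a common plane and $a<b$, so at each point $P=0$ or $Q=0$. The proposition follows. ∎

## 6. Proofs of the main results

*Proof of Theorem A.* By Takahashi's theorem [T], the restrictions to $M$ of linear functions on $\mathbb R^{N+1}$ satisfy $-\Delta u=nu$. Every tangent vector is the gradient of such a function at its base point. By Proposition 3.1 with $\lambda=n$, every tangent plane has curvature $n/\mu_{k+1}$ or $n/\mu_k$. The bundle of tangent planes is connected, so only one value occurs. ∎

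For Theorem B we use a classical fact about nullity distributions; see Maltz [M]. For a constant $\kappa$, let
$$\operatorname{Rm}^\kappa(v,w)z=\operatorname{Rm}(v,w)z-\kappa\big(\langle w,z\rangle v-\langle v,z\rangle w\big),$$
and let $\mathcal N_x=\{v\in T_xM:\operatorname{Rm}^\kappa(v,\cdot)=0\}$. On the open set $O$ where $\dim\mathcal N_x$ is minimal, $\mathcal N$ is a smooth integrable distribution with totally geodesic leaves. These leaves are complete if $M$ is complete.

*Proof of Theorem B.* Let $u\ne0$ be a $\lambda$-eigenfunction, and let $a,b$ be as in Proposition 3.1. By unique continuation, the set $\{\nabla u\ne0\}$ is dense.

For $\kappa\in\{a,b\}$, let $M_\kappa$ be the set of points having a unit tangent vector that lies only in planes of curvature $\kappa$. The sets $M_a$ and $M_b$ are closed and disjoint, and their union is dense by Proposition 3.1. Since $M$ is connected, $M=M_\kappa$ for one value of $\kappa$. Hence, wherever $\nabla u\ne0$, every plane containing $\nabla u$ has curvature $\kappa$.

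For each $v$, the quadratic form $w\mapsto\langle\operatorname{Rm}^\kappa(w,v)v,w\rangle$ is semidefinite and vanishes at $\nabla u$. Therefore $\operatorname{Rm}^\kappa(\nabla u,v)v=0$. It follows that $\langle\operatorname{Rm}^\kappa(\nabla u,v)w,z\rangle$ is alternating in $v,w,z$, so it vanishes by the first Bianchi identity. Thus $\nabla u\in\mathcal N$ everywhere.

Suppose that $\mathcal N\ne TM$ on $O$, and pick $x\in O$ with $\nabla u(x)\ne0$. Since the leaves are totally geodesic, the Hessian of $u$ preserves $\mathcal N_x$. Being symmetric, it has a unit eigenvector $e\in\mathcal N_x^\perp$.

Take a curve $x(s)$ in $O$ with $x(0)=x$ and $x'(0)=e$, and consider the geodesics
$$\gamma_s(t)=\exp_{x(s)}(t\nabla u).$$
Each stays in a leaf for all time. The variation field $J$ along $\gamma_0$ has $J(0)=e$ and $J'(0)\in\mathbb Re$. Because $\gamma_0'\in\mathcal N$, the Jacobi equation is
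$$J''+\kappa|\nabla u(x)|^2J=0.$$
So $J$ is a nonzero sinusoidal function times the parallel translate of $e$, and this translate stays in $\mathcal N^\perp$. In particular, there is a time $t_0$ with $J(t_0)=0$ and $0\ne J'(t_0)\in\mathcal N^\perp$.

On the other hand, let $Y$ be any local section of $\mathcal N^\perp$ near $\gamma_0(t_0)$. Differentiating $\langle\gamma_s'(t_0),Y\rangle=0$ at $s=0$ gives $\langle J'(t_0),Y\rangle=0$, because $J(t_0)=0$. This is a contradiction.

Hence the minimal dimension of $\mathcal N$ is $n$, and $\sec\equiv\kappa$. ∎

*Proof of Corollary C.* By Lichnerowicz's estimate, every positive eigenvalue $\lambda$ is at least $K_{\min}\mu_1$. If $\lambda$ lies in no band, then $K_{\max}\mu_k<\lambda<K_{\min}\mu_{k+1}$ for some $k\ge1$. This gives $\lambda/\mu_{k+1}<\sec<\lambda/\mu_k$, contradicting Theorem B. The last assertion is also immediate from Theorem B. ∎

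*Proof of Corollary D.* Let $\varphi$ be the immersion. The length $|H|$ is constant, and it is positive because $M$ is closed. The shape operator $A_H$ is a Codazzi tensor of constant trace $n|H|^2$. On a closed manifold with $\sec>0$, a Codazzi tensor of constant trace is a multiple of the metric [B, Theorem 16.9]. Thus $A_H=|H|^2\,\mathrm{Id}$ and $dH=-|H|^2d\varphi$.

After a translation, $H=-|H|^2\varphi$. Hence $M$ is minimal in the sphere of radius $1/|H|$, and Theorem A applies after rescaling. ∎

## References

[B] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[BKSS] K. Benko, M. Kothe, K.-D. Semmler and U. Simon, *Eigenvalues of the Laplacian and curvature*, Colloq. Math. 42 (1979).

[dCW] M. do Carmo and N. Wallach, *Minimal immersions of spheres into spheres*, Ann. of Math. 93 (1971).

[DGL1] W. Ding, J. Ge and F. Li, *On Simon's third gap conjecture for minimal surfaces in spheres*, arXiv:2603.03070.

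[DGL2] W. Ding, J. Ge and F. Li, *A proof of the Simon conjecture and curvature rigidities*, arXiv:2609.20180.

[GK] V. Guillemin and D. Kazhdan, *Some inverse spectral results for negatively curved n-manifolds*, Proc. Sympos. Pure Math. 36 (1980).

[GPSU] C. Guillarmou, G. Paternain, M. Salo and G. Uhlmann, *The X-ray transform for connections in negative curvature*, Comm. Math. Phys. 343 (2016).

[I] T. Itoh, *On Veronese manifolds*, J. Math. Soc. Japan 27 (1975); Addendum, ibid. 30 (1978).

[KS] M. Kozlowski and U. Simon, *Minimal immersions of 2-manifolds into spheres*, Math. Z. 186 (1984).

[LWX] S. Lin, H. Wang and G. Xu, *Eigenvalues on spheres*, arXiv:2607.11544.

[M] R. Maltz, *The nullity spaces of curvature-like tensors*, J. Differential Geom. 7 (1972).

[PSU] G. Paternain, M. Salo and G. Uhlmann, *Invariant distributions, Beurling transforms and tensor tomography in higher dimensions*, Math. Ann. 363 (2015); arXiv:1404.7009.

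[T] T. Takahashi, *Minimal immersions of Riemannian manifolds*, J. Math. Soc. Japan 18 (1966).
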